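\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\Kb}{\overline K}

\title[Abundance along numerically trivial subschemes]{On the abundance theorem along numerically trivial subschemes in positive characteristic}
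\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a nef log canonical divisor of a projective semi-log canonical pair over a field of positive characteristic is $\mathbb Q$-linearly trivial on every closed subscheme on which it is numerically trivial. The dimension and the field are arbitrary, and resolution of singularities is not assumed.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
According to the abundance conjecture, a nef log canonical divisor $K_X+\Delta$ should be semi-ample. In particular, it should be torsion on each subscheme on which it is numerically trivial. In characteristic zero, the case $K_X+\Delta\equiv0$ is due to Kawamata~\cite{Kaw85} for canonical singularities, to Nakayama~\cite{Nak04} for klt pairs, and to Campana--Koziarz--P\u aun~\cite{CKP12}, Gongyo~\cite{Gon13} and Kawamata~\cite{Kaw13} for lc pairs. Gongyo's theorem also covers semi-log canonical (slc) pairs.

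In characteristic $p>0$, Ejiri~\cite{Eji21} treated the case $K_X+\Delta\equiv0$ for strongly $F$-regular pairs of index prime to $p$ over an algebraically closed field, when the geometric generic fiber of the Albanese morphism is also strongly $F$-regular. Fan and Zhang~\cite[Theorem~1.1]{FZ26} removed the hypothesis on the fiber, as part of a structure theorem for pairs with numerically semi-ample anti-canonical divisor. In low dimensions, abundance is known for slc surfaces \cite{Tan13,Pos21b}, and for lc and slc threefolds over algebraically closed fields with $p>42$ \cite{BWX26,Qin26}.

We remove the assumptions on $F$-singularities, on the index, on normality and on the field. Moreover, we require numerical triviality only along a subscheme.

\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a projective slc pair over a field $\Bbbk$ of characteristic $p>0$ such that $K_X+\Delta$ is nef. Let $Z$ be a closed subscheme of $X$, or more generally of $X\otimes_\Bbbk\Bbbk'$ for a field extension $\Bbbk'/\Bbbk$. If $(K_X+\Delta)|_Z$ is numerically trivial, then it is $\mathbb Q$-linearly trivial.
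\end{thm}

The subscheme $Z$ may be reducible and arbitrarily singular, and it need not be related to the lc centers. Taking $Z=X$, we obtain the analog of Gongyo's theorem.

\begin{cor}\label{cor:CY}
Let $(X,\Delta)$ be a projective slc pair over a field of characteristic $p>0$. If $K_X+\Delta\equiv0$, then $K_X+\Delta\sim_{\mathbb Q}0$.
\end{cor}

Together with theorems of Cascini--Tanaka~\cite{CT20} and Keel~\cite{Kee99}, Theorem~\ref{thm:main} also gives numerical criteria for semi-ampleness.

\begin{cor}\label{cor:semiample}
Let $(X,\Delta)$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Let $g:Z\to X$ be a morphism from a projective $\Bbbk$-scheme. If $g^*(K_X+\Delta)$ is numerically equivalent to a semi-ample $\mathbb Q$-line bundle, then it is semi-ample.
\item If $K_X+\Delta$ is numerically trivial on its exceptional locus (the union of the subvarieties on which it is not big), then it is semi-ample.
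\end{enumerate}
\end{cor}

Neither nefness nor the condition on singularities can be dropped. Let $X=\mathbb P(\OO\oplus\mathcal N)$, where $\mathcal N$ is a non-torsion line bundle of degree zero on an elliptic curve, and let $C$ be one of the two disjoint sections. Then $K_X|_C$ and $K_X+2C$ are numerically trivial, and neither is torsion. We do not prove the abundance conjecture itself in positive numerical dimension, and we obtain no bound on the order of torsion.

Let us outline the proof. We reduce to a finitely generated ground field $K$, and put $\LL=\OO_X(r(K_X+\Delta))$. Suppose first that $X$ is normal. We show that small ample twists of the powers of $\LL$ have many sections of controlled height (Theorem~\ref{thm:gen}). The reason is that a failure of this would produce, by means of the Cartier operator, a valuation with negative log discrepancy. It follows that the height associated with $\LL$ is bounded below, and hence that $\LL$ is torsion on the normalization of $Z$.

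The remaining obstruction consists of gluing constants in $\Kb^\times$. For each place $w$, we construct valuations on the fibers of $\LL$ for which every trivialization along a complete curve has constant value. These valuations are compatible with adjunction (Proposition~\ref{prop:adj}), so they are well defined even when $X$ is not normal. Therefore the gluing constants are units at all places, that is, roots of unity.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and conventions}
A \emph{variety} is an integral separated scheme of finite type over a field. Boundaries are effective $\mathbb Q$-divisors. A normal pair is \emph{lc} if $K_X+\Delta$ is $\mathbb Q$-Cartier and all prime divisors on all normal birational models have non-negative log discrepancy. A pair $(X,\Delta)$ is \emph{slc} if $X$ is reduced, equidimensional, $S_2$ and at worst nodal in codimension one, $\Delta$ contains no node, $K_X+\Delta$ is $\mathbb Q$-Cartier, and the normalization is lc for the sum of the conductor and the preimage of $\Delta$. Inseparable nodes are allowed; see \cite[Chapter~5]{Kol13} and \cite[\S3]{Pos21a}.

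Throughout, $K\subseteq F$ are infinite finitely generated fields of characteristic $p$, and $n$ is the transcendence degree of $F$ over $\Fp$. The letter $q$ denotes a power of $p$.

Valuations are real-valued unless stated otherwise. A valuation of $F$ is \emph{divisorial} if it is a positive multiple of $\ord_P$ for a prime divisor $P$ on a normal $\Fp$-variety with function field $F$. This property is preserved by finite extensions, by Gauss extensions with commensurable weights, and by non-trivial restrictions to subfields. A divisorial valuation can be extracted by repeatedly blowing up its center \cite[Lemma~2.45]{KM98}.

A \emph{place} is a valuation $w$ of $\Kb$ such that $w|_K$ is divisorial with value group $\mathbb Z$. We write $\OO_w\subset K$ for the valuation ring and $\pi$ for a uniformizer. An element of $\Kb^\times$ that has value zero at all places is algebraic over $\Fp$, hence a root of unity. Let $\Val_w(F)$ be the space of valuations of $F$ extending $w|_K$, with the topology of pointwise convergence. A \emph{test set} is a non-empty finite set of divisorial valuations in $\Val_w(F)$.

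\subsection{Pluricanonical forms}
Put $\Omega:=\bigwedge^n\Omega^1_{F/\Fp}$. Elements of $\Omega^{\otimes m}$, where $m\in\mathbb Z$, are called \emph{$m$-canonical forms}. For a $p$-basis $x=(x_1,\dots,x_n)$ of $F$, we set
$$
\eta_x:=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},\qquad
\theta_i:=x_i\frac{\partial}{\partial x_i},
$$
and we expand $f\in F$ as $f=\sum_{\beta\in\{0,\dots,q-1\}^n}f_{q,\beta}^{\,q}\,x^\beta$. The Cartier operator $\kappa:\Omega\to\Omega$ is given by $\kappa(f\eta_x)=f_{p,0}\,\eta_x$ and does not depend on $x$. We extend it to $\kappa:\Omega^{\otimes(pm+1)}\to\Omega^{\otimes(m+1)}$ by $\kappa(\sigma^p\eta)=\sigma\kappa(\eta)$. For every prime divisor $P$, we have
\begin{equation}\label{eq:cartier}
\ord_P\kappa(\sigma)\ge\lfloor\ord_P(\sigma)/p\rfloor .
\end{equation}
An $m$-canonical form with $\ord_P\sigma\ge-m$ has a residue $\Res\sigma$, which is an $m$-canonical form of the function field of $P$. The residue is multiplicative and commutes with $\kappa$.

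Let $X$ be a normal $K$-variety with function field $F$. It is a localization of an $\Fp$-variety, so its canonical sheaf is isomorphic to the sheaf of forms in $\Omega$ that are regular in codimension one. We thus regard $\OO_X(mK_X+E)$ as the sheaf of $m$-canonical forms $\sigma$ with $\dv\sigma+E\ge0$.

\subsection{Izumi's inequality and heights}
A \emph{graded semivaluation} on a graded ring is a function $\ell$ from the homogeneous elements to $\mathbb R\cup\{\infty\}$ such that $\ell(gg')=\ell(g)+\ell(g')$, and $\ell(g+g')\ge\min\{\ell(g),\ell(g')\}$ when $g$ and $g'$ have the same degree.

\begin{lem}\label{lem:izumi}
Assume that $K$ is separably closed in $F$. Let $S\subseteq F[T]$ be a $K$-subalgebra generated by finitely many homogeneous elements $g_i$, and let $v\in\Val_w(F)$ be divisorial. For every $c$ there is $c'$ such that
$$v(f)\le\ell(fT^k)+c'k$$
for all $0\ne fT^k\in S$ with $k\ge1$ and all graded semivaluations $\ell$ on $S$ that extend $w|_K$ and satisfy $\ell(g_i)\ge-c$.
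\end{lem}
\begin{proof}
Extend $v$ to the Gauss valuation with $v(T)=0$. Choose an integer $N\ge c$ with $v(\pi^Ng_i)>0$ for all $i$, and let $S^\circ$ be the normalization of $\OO_w[\pi^Ng_i]$. It is graded, and $S^\circ_0$ is a discrete valuation ring by the assumption on $K$. The center of $v$ is the homogeneous maximal ideal $\mathfrak m$. The Izumi--Rees theorem \cite{Ree89,HS01} says that a divisorial valuation centered at the maximal ideal of an excellent normal local domain satisfies $v\le c_1(\ord_{\mathfrak m}+1)$ for some $c_1$.

After multiplying $f$ by a power of $\pi$, we have $fT^k\in S^\circ\setminus\pi S^\circ$. Then $\ell(fT^k)\ge0$ by integral dependence. Also $\ord_{\mathfrak m}(fT^k)<k+e$, where $e$ is the ramification index of $S_0^\circ$ over $\OO_w$. The assertion follows.
\end{proof}

Fix a normal projective $\Fp$-variety $B$ with function field $K$ and an ample divisor on it. These define Weil heights over $\Kb$, and they satisfy Northcott's finiteness property because the constant field is finite; see \cite[Chapters~3--5]{Lan83}.

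\begin{lem}\label{lem:height}
Let $\mathcal N$ be a numerically trivial line bundle on a normal projective $\Kb$-variety $V$. If the height $h_{\mathcal N}$ is bounded below on $V(\Kb)$, then $\mathcal N$ is torsion.
\end{lem}
\begin{proof}
A power of $\mathcal N$ is the pullback of $P=t_a^*\Theta-\Theta$ from the Albanese variety $A$, where $\Theta$ is symmetric and ample and $a\in A(\Kb)$. The canonical height $\hat h_P$ is additive, and it is bounded below on the image of $V$. Since the sum map $V^N\to A$ is surjective for some $N$, it is bounded below on $A(\Kb)$, so it vanishes. Hence $2\hat h_\Theta(a)=\hat h_P(a)=0$, and $a$ is torsion by Northcott's property.
\end{proof}

\section{Weights of pluricanonical forms}\label{sec:weights}
In this section, we compare arbitrary valuations with divisorial ones. The following notion is an absolute version of the weight function of Musta\c t\u a--Nicaise~\cite{MN15} and of Temkin's K\"ahler seminorm~\cite{Tem16}. A related log discrepancy function, defined by $p^{-e}$-linear maps, was studied by Canton~\cite{Can17}.

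\begin{defn}
For a valuation $v$ of $F$ and an $m$-canonical form $\sigma$ with $m>0$, we set
$$\wt_v(\sigma):=\sup_x v(\sigma/\eta_x^m)\in\mathbb R\cup\{\infty\},$$
where $x$ runs over all $p$-bases. For a test set $\Sigma$, we put $\wt_\Sigma:=\min_{v\in\Sigma}\wt_v$.
\end{defn}

The weight is lower semicontinuous in $v$. We have $\wt_v(f\eta_x^m)=v(f)+m\wt_v(\eta_x)$ and $\wt_v(\eta_x)\ge0$. If these weights are finite, then $\inf_x\wt_v(\eta_x)=0$. For a prime divisor $P$, the minimum of $\ord_P\eta_x$ is $-1$. Hence
$$\wt_{\ord_P}(\sigma)=\ord_P\sigma+m.$$
For divisorial $v$, we use this formula to define $\wt_v$ for all $m\in\mathbb Z$. Then \eqref{eq:cartier} gives $\wt_v(\kappa\sigma)\ge\wt_v(\sigma)/p$. If $\omega$ generates $\OO_X(r(K_X+\Delta))$ at the center of $P$, then $\wt_{\ord_P}(\omega)$ is $r$ times the log discrepancy of $P$.

\begin{lem}\label{lem:basic}
Let $x$ be a $p$-basis and let $v$ be a valuation with $\varepsilon:=\wt_v(\eta_x)<\infty$.
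\begin{enumerate}
\item For all $f\in F$, we have $v(\theta_if)\ge v(f)-\varepsilon$ and $v(f_{p,\beta}^{\,p}x^\beta)\ge v(f)-n(p-1)\varepsilon$.
\item There is $c$ such that $v(f_{q,\beta})\ge v(f)/q-c$ for all $f$, $q$ and $\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\theta_if\ne0$, then replacing $x_i$ by $f$ gives a $p$-basis $x'$ with $\eta_{x'}=(\theta_if/f)\eta_x$. This proves the first inequality. The second follows from $f_{p,\beta}^{\,p}x^\beta=\prod_i\bigl(1-(\theta_i-\beta_i)^{p-1}\bigr)f$. Iterating it, we get $v(f_{q,\beta}^{\,q}x^\beta)\ge v(f)-n(q-1)\varepsilon$, which implies (2).
\end{proof}

The next proposition is our substitute for resolution of singularities. The finite set $\Xi$ in its proof is borrowed from the proof of Christol's theorem \cite{CKMR80}.

\begin{prop}\label{prop:approx}
Let $\omega$ be an $m$-canonical form with $m>0$, and let $v$ be a valuation with $\wt_v(\omega)<0$. Let $R\subseteq F$ be a subring essentially of finite type over $\Fp$, and let $\Phi\subset F^\times$ be finite. Then there is a non-empty finite set $\Psi\subset F^\times$, on which $v$ is positive, with the following property. For every divisorial valuation $u$ that is non-negative on $R$ and positive on $\Psi$, there is a divisorial valuation $u'$ such that
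$$\wt_{u'}(\omega)<0,\qquad u'\ge0\text{ on }R,\qquad u'=u\text{ on }\Phi,\qquad u'\le u\text{ on }R[\Phi].$$
\end{prop}
\begin{proof}
Put $M:=4nm$. Choose $x$ with $n(p-1)\wt_v(\eta_x)<-\wt_v(\omega)/M$, and put $b:=\eta_x^m/\omega$. Then $v(b)\ge-\wt_v(\omega)>0$. Write $R$ as a localization of a finitely generated ring $R_0$.

On a normal projective $\Fp$-model of $F$, take a divisor $E$ that is at least the sum of the zero divisors of the $x_i$, and set
$$\Xi:=\{f\in F\mid\dv(f\eta_x)+E\ge0\}.$$
This is a finite set. It is stable under $f\mapsto f_{p,\beta}$ by \eqref{eq:cartier}, since $f_{p,\beta}\eta_x=\kappa(x^{-\beta}f\eta_x)$. We take $E$ so large that $\Xi$ contains $\Phi$, $b$, the $x_i$, ring generators of $R_0$ and field generators of $F$. Let $\Psi$ consist of $b$ and the non-zero elements $b\,(f_{p,\beta}^{\,p}x^\beta/f)^M$ with $0\ne f\in\Xi$. By Lemma~\ref{lem:basic}, $v$ is positive on $\Psi$.

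Let $u$ be as in the statement, and put $\delta:=u(b)/M>0$. For $f\in\Xi$ we have $u(f_{p,\beta}^{\,p}x^\beta)\ge u(f)-\delta$. Since $\Xi$ is stable, iteration gives
\begin{equation}\label{eq:iterate}
u(f_{q,\beta}^{\,q}x^\beta)\ge u(f)-\delta\,\frac{q-1}{p-1}\qquad(f\in\Xi).
\end{equation}
Let $\Theta:F\to F[[t_1,\dots,t_n]]$ be the Taylor homomorphism, determined by $\Theta\equiv\mathrm{id}$ modulo $(t)$ and $\Theta(x_i)=x_i(1+t_i)$. Take $\alpha\ne0$, and let $q$ be minimal with $q>\max\alpha_i$. The coefficient of $t^\alpha$ in $\Theta(f)$ is $\sum_\beta\binom\beta\alpha f_{q,\beta}^{\,q}x^\beta$. For $f\in\Xi$, its value is at least $u(f)-2\delta|\alpha|$ by \eqref{eq:iterate}.

Thus $\Theta$ maps $\Fp[\Xi]$ into the ring of series $\sum a_\alpha t^\alpha$ with $u(a_\alpha)+3\delta|\alpha|\to\infty$. Let $G$ be the Gauss valuation $\min_\alpha(u(a_\alpha)+3\delta|\alpha|)$ of this ring, extended to its fraction field, and put $u':=G\circ\Theta$. We have $G(\Theta f-f)>u(f)$ for $0\ne f\in\Xi$. Hence $u'=u$ on $\Xi$, and $G(\Theta f-f)>0$ for $f\in R_0$. It follows that $u'$ is non-negative on $R_0$ and vanishes on the elements inverted in $R$, so $u'\ge0$ on $R$. Looking at constant terms, we get $u'\le u$ on $\Fp[\Xi]$, and so on $R[\Phi]$.

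The valuation $u'$ is non-trivial, and its restriction to $\Fp(x)$ is induced by the divisorial valuation $G|_{F(t)}$. Hence $u'$ is divisorial. Finally, $\Theta\circ\theta_i=(1+t_i)\partial_{t_i}\circ\Theta$, so $u'(\theta_if/f)\ge-3\delta$ for all $f\in F^\times$. Since $\eta_y/\eta_x=\det(\theta_iy_j/y_j)$ for every $p$-basis $y$, we get $\wt_{u'}(\eta_x)\le3n\delta$. Therefore $\wt_{u'}(\omega)\le-u(b)+3nm\delta<0$.
\end{proof}

\begin{cor}\label{cor:lc}
Let $(X,\Delta)$ be an lc pair over $K$. Let $v$ be a valuation with center $\xi\in X$, and let $\omega$ generate $\OO_X(r(K_X+\Delta))$ at $\xi$. Then $\wt_v(\omega)\ge0$.
\end{cor}
\begin{proof}
Otherwise, apply Proposition~\ref{prop:approx} with $R=\OO_{X,\xi}$, taking for $u$ a divisorial valuation with the same center on $R[\Psi]$ as $v$. Then $u'$ is a divisor over $X$ with negative log discrepancy.
\end{proof}

\begin{cor}\label{cor:finite}
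Let $A\subset F$ be a finitely generated $K$-algebra, let $\omega\ne0$ be an $r$-canonical form with $r>0$, let $x$ be a $p$-basis, and let $c,\delta>0$. Put
$$\mathcal V:=\{v\in\Val_w(F)\mid \wt_v(\eta_x)\le c\text{ and }|v(x_i)|\le c\text{ for all }i\}.$$
Then there is a test set $\Sigma$ such that $\wt_v(f\omega^k)\ge\wt_\Sigma(f\omega^k)-\delta k$ for all $v\in\mathcal V$, $f\in A$ and $k\ge1$.
\end{cor}
\begin{proof}
For each $f\in F^\times$, the function $v\mapsto v(f)$ is bounded on $\mathcal V$. For $f\in\Fp[x]$, this follows from Lemma~\ref{lem:basic} by induction on the degree, because $f$ is a $p$-th power or has a non-zero partial derivative. The general case follows since $F$ is algebraic over $\Fp(x)$. Hence $\mathcal V$ is compact, and it suffices to find $\Sigma$ that works near a given $v_0\in\mathcal V$.

We may assume that $A$ has fraction field $F$. Choose integers $a$ and $m>0$ with $\wt_{v_0}(\omega)<a/m<\wt_{v_0}(\omega)+\delta$. Apply Proposition~\ref{prop:approx} to $v_0$, $\pi^{-a}\omega^m$, $R=\OO_w$ and a set $\Phi\ni\pi$ with $R[\Phi]=A$. For large $N$, the valuation $v_0$ is positive on the elements $g^N/\pi$ ($g\in\Psi$) and $\pi^Nf$ ($f\in\Phi$). Let $R'$ be the normalization of the $\OO_w$-algebra that they generate. Let $u_1,\dots,u_s\in\Val_w(F)$ correspond to the minimal primes over $\pi R'$, and put $\Sigma:=\{u_1',\dots,u_s'\}\subset\Val_w(F)$.

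Every $v$ near $v_0$ is non-negative on $R'$. As $R'$ is normal, this gives $v\ge\min u_i$ on $R'[1/\pi]\supseteq A$, and so $v\ge\min u_i'$ on $A$. By semicontinuity, we also have $\wt_v(\omega)>a/m-\delta>\wt_{u_i'}(\omega)-\delta$ near $v_0$.
\end{proof}

\begin{lem}\label{lem:residue}
Let $D$ be a prime divisor on a normal affine $K$-variety $\Spec A$ with function field $F$, and let $\omega$ be an $r$-canonical form with $\ord_D\omega=-r$. For every divisorial $u\in\Val_w(K(D))$, there is a divisorial $v\in\Val_w(F)$ such that $\wt_v(f\omega^k)\le\wt_u(\Res(f\omega^k))$ for all $f\in A$ and $k\ge1$.
\end{lem}
\begin{proof}
Consider the rank two valuation ring composed of $\ord_D$ and $u$. Choose a finitely generated normal $\OO_w$-subalgebra $R$ of it with $A\subseteq R[1/\pi]$ whose image generates the residue field of $u$. By the dimension formula, the center on $R$ has height two. By resolution of excellent surfaces \cite{Lip78}, the valuation ring dominates a two-dimensional regular local ring $R'\supseteq R$ with parameters $s,t$ such that $\ord_s=\ord_D$ and the divisors of $\pi$ and $\omega$ are supported on $st=0$. Then $\pi$ is a unit times $t^e$, and $R'/(s)$ is the valuation ring of $u$. Put $v:=e^{-1}\ord_t$. We have $\wt_v(\omega)=\wt_u(\Res\omega)$, and $v(f)\le u(f|_D)$ for all $f\in R'[1/t]\supseteq A$.
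\end{proof}

\section{Filtrations compatible with the Cartier operator}\label{sec:filtration}
Consider the $\mathbb Z^3$-graded ring
$$\mathcal K(F):=\bigoplus_{m,i,j\in\mathbb Z}\Omega^{\otimes m}\,U^iT^j.$$
In degree $(pm+1,pi,pj)$, we set $\kappa(\sigma U^{pi}T^{pj}):=\kappa(\sigma)U^iT^j$. For a graded ring $\RR$, let $\RR^\bullet$ be the set of non-zero homogeneous elements. In this section, $\RR\subseteq\mathcal K(F)$ is a graded subring stable under $\kappa$ such that $\RR^\bullet$ generates the group $\mathcal K(F)^\bullet$.

\begin{defn}
A \emph{Cartier filtration} on $\RR$ is a function $\mu:\RR^\bullet\to\mathbb R$, extended by $\mu(0)=\infty$, such that
\begin{enumerate}
\item[(F1)] $\mu(gg')\ge\mu(g)+\mu(g')$, and $\mu(g+g')\ge\min\{\mu(g),\mu(g')\}$ when the degrees agree;
\item[(F2)] $\sup_{N\ge1}\mu(g^N)/N<\infty$ for every $g\in\RR^\bullet$;
\item[(F3)] $\mu(\kappa g)\ge\mu(g)/p$ whenever $\kappa g$ is defined.
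\end{enumerate}
A homomorphism $\ell:\mathcal K(F)^\bullet\to\mathbb R$ is \emph{admissible} if $\ell\ge\mu$ on $\RR^\bullet$, the restriction $v_\ell:=\ell|_{F^\times}$ is a valuation, and $\ell(\eta_y)\ge0$ for every $p$-basis $y$.
\end{defn}

The last condition implies that
\begin{equation}\label{eq:admissible}
\ell(\sigma)\ge\wt_{v_\ell}(\sigma)\qquad\text{for all }0\ne\sigma\in\Omega^{\otimes m},\ m>0.
\end{equation}

\begin{prop}\label{prop:max}
Let $\mu$ be a Cartier filtration on $\RR$. Fix a $p$-basis $x$ and $b\in\RR^\bullet$ such that $bx_i^{\pm1}$, $b\eta_x^{\pm1}$, $bU^{\pm1}$ and $bT^{\pm1}$ lie in $\RR$. Then for every $h\in b\RR^\bullet$ there is an admissible $\ell$ with $\ell(h)\le\mu(h\eta_x)$.
\end{prop}
\begin{proof}\setcounter{step}{0}
\begin{step}
Put $\bar\mu(g):=\lim_N\mu(g^N)/N$. This limit is finite and at least $\mu(g)$. The function $\bar\mu$ satisfies (F1), because $(g+g')^q=g^q+g'^q$. Suppose that $g$ and $g\eta_y$ lie in $\RR^\bullet$. For $q=p^e$ we have $\kappa^e(g^q\eta_y)=g\eta_y$, so $q\mu(g\eta_y)\ge\mu(g^{q-1})+\mu(g\eta_y)$. Letting $q\to\infty$, we obtain
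\begin{equation}\label{eq:logform}
\mu(g\eta_y)\ge\bar\mu(g).
\end{equation}
Let $\mathcal B:=\RR[h^{-1}]$. For $g\in\mathcal B^\bullet$, define $\varphi(g)\in(-\infty,\infty]$ as the limit of the non-decreasing sequence $\bar\mu(h^Ng)-N\bar\mu(h)$. Then $\varphi\ge\mu$ on $\RR^\bullet$, $\varphi(1)=0$ and $\varphi(h^{-1})=-\bar\mu(h)$. Moreover, $\varphi$ has the following properties:
\begin{itemize}
\item[($*$)] it satisfies (F1); $\varphi(g^N)=N\varphi(g)$ for $N\ge1$; and $\varphi(g\eta_y)\ge\varphi(g)$ whenever $g,g\eta_y\in\mathcal B^\bullet$.
\end{itemize}
In particular, $\varphi$ is finite on homogeneous units.
\end{step}
\begin{step}
We show that $\varphi$ is finite, and that for each $a\in\mathcal B^\bullet$ there is a constant $c(a)$ with
\begin{equation}\label{eq:bounded}
\varphi(ga)\le\varphi(g)+c(a)\qquad\text{for all }g\in\mathcal B^\bullet.
\end{equation}
Since $\eta_x$, $U$ and $T$ are units of $\mathcal B$, the ideal $a\mathcal B$ contains a non-zero element of $F$. This element is algebraic over $\Fp[x^{\pm1}]\subseteq\mathcal B$, so $a\mathcal B$ contains a non-zero Laurent polynomial $f$. We may assume that its constant term is $1$. Then $\kappa^e(f\eta_x)=\eta_x$ for some $q=p^e$. Put $g':=h^Ng$ with $N\gg0$. By \eqref{eq:logform} and (F3),
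$$\bar\mu(g'^qf)\le\mu(g'^qf\eta_x)\le q\,\mu(g'\eta_x).$$
Passing to the limit, we get
$$\varphi(ga)+(q-1)\varphi(g)+\varphi(f/a)\le\varphi(g^qf)\le q\varphi(g\eta_x)\le q\varphi(g)-q\varphi(\eta_x^{-1}).$$
The case $g=1$ shows that $\varphi(a)$ is finite for every $a$, and then \eqref{eq:bounded} follows.
\end{step}
\begin{step}
We argue as in the proof that a Banach ring has non-empty spectrum \cite[Theorem~1.2.1]{Ber90}. Consider the functions $\psi:\mathcal B^\bullet\to\mathbb R$ with $\psi\ge\varphi$ that satisfy ($*$) and \eqref{eq:bounded}, with the same constants $c(a)$. They satisfy $\psi(a)\le c(a)$, so Zorn's lemma provides a maximal one, say $\ell$.

For $g\in\mathcal B^\bullet$, let $\ell_g(a)$ be the limit of the non-decreasing sequence $\ell(g^Na)-N\ell(g)$, which is bounded by $c(a)$. The conditions ($*$) and \eqref{eq:bounded} pass to $\ell_g$, so $\ell_g=\ell$ by maximality. The term $N=1$ gives $\ell(ga)=\ell(g)+\ell(a)$. Thus $\ell$ extends to a homomorphism on $\mathcal K(F)^\bullet$, and it is admissible by ($*$). Finally,
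$$\ell(h)=-\ell(h^{-1})\le-\varphi(h^{-1})=\bar\mu(h)\le\mu(h\eta_x)$$
by \eqref{eq:logform}.\qedhere
\end{step}
\end{proof}

We deduce a generic generation theorem. The use of the Frobenius trace for such statements is familiar from \cite{Pat14,EP23}. Proposition~\ref{prop:max} allows us to assume only log canonicity.

A \emph{model} of a normal projective $K$-variety $X$ is a normal projective $\Fp$-variety $\mathcal X$ with a morphism to $B$ whose generic fiber is $X$. Fix generators $t_1,\dots,t_d$ of the field $K$. On each model, let $A$ be the non-zero effective vertical divisor with coefficients $\max\{0,-\ord_Pt_1,\dots,-\ord_Pt_d\}$. We denote the closure of $\Delta$ again by $\Delta$.

\begin{thm}\label{thm:gen}
Let $(X,\Delta)$ be a projective lc pair over $K$. Take $r>0$ such that $r\Delta$ is integral and $\LL:=\OO_X(r(K_X+\Delta))$ is invertible. Let $H$ be a big base point free Cartier divisor on a model $\mathcal X$ that is ample on $X$. Then there are $\gamma\in F^\times$ and $j_1\ge0$ such that, for all $k,j\ge0$, the space $\gamma\cdot H^0(X,\LL^k(jH))$ is contained in the $K$-span of
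$$H^0\bigl(\mathcal X,\ rk(K_{\mathcal X}+\Delta+(d+1)A)+(j+j_1)H\bigr).$$
\end{thm}
\begin{proof}
For integers $m,i,j,\lambda$, put
\begin{align*}
V_{m,i,j}&:=H^0(X,\,mK_X+ir\Delta+jH),\\
W^\lambda_{m,i,j}&:=H^0(\mathcal X,\,m(K_{\mathcal X}+(d+1)A)+ir\Delta+jH-\lambda A).
\end{align*}
The ring $\RR:=\bigoplus V_{m,i,j}U^iT^j$ satisfies our standing assumptions, by \eqref{eq:cartier} and the ampleness of $H|_X$. Let $\mu(\sigma U^iT^j)$ be the largest $\lambda$ such that $\sigma$ lies in the $K$-span of $W^\lambda_{m,i,j}$. Some $\lambda$ has this property, since vertical poles outside $A$ can be cleared by a non-zero polynomial in the $t_l$. Taking degrees on $\mathcal X$ shows that a largest one exists and that (F2) holds. Condition (F1) is clear.

To check (F3), note that $K=\sum_\alpha K^pt^\alpha$, where $0\le\alpha_l<p$, and that $\dv t^\alpha\ge-d(p-1)A$. Let $\sigma\in W^\lambda_{pm+1,pi,pj}$ and $\lambda':=\lceil\lambda/p\rceil$. Then
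$$\dv(t^\alpha\sigma)+p\bigl((m+1)(d+1)A+ir\Delta+jH-\lambda'A\bigr)\ge(\lambda+p-1-p\lambda')A\ge0.$$
Hence $\kappa(t^\alpha\sigma)\in W^{\lambda'}_{m+1,i,j}$ by \eqref{eq:cartier}, which proves (F3).

Let $\ell$ be admissible. We claim that $\ell(\sigma U^kT^j)\ge0$ for $0\ne\sigma\in V_{rk,k,j}$ and $k,j\ge0$. Since $\mu\ge0$ on $K^\times$, the valuation $v_\ell$ is trivial on $K$, so it has a center $\xi\in X$. Write $\sigma=f\omega^ke^j$, where $f\in\OO_{X,\xi}$, the form $\omega$ generates $\LL$ at $\xi$, and $e\in H^0(\mathcal X,H)$ generates $\OO(H)$ at $\xi$. Then $\ell(f)\ge0$, $\ell(eT)\ge\mu(eT)\ge0$ and $\ell(U)\ge\mu(U)\ge0$. Also $\ell(\omega)\ge0$ by \eqref{eq:admissible} and Corollary~\ref{cor:lc}. This proves the claim.

Choose $x$ and $b=\gamma_0T^{j_0}$ as in Proposition~\ref{prop:max}. By that proposition and the claim, $\mu(\sigma U^kT^jb\,\eta_x)\ge\mu(b)$. Dividing by $\eta_x$, we see that $\gamma_0\sigma$ lies in the $K$-span of
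$$H^0(\mathcal X,\,rk(K_{\mathcal X}+\Delta+(d+1)A)+jH+E)$$
for a divisor $E$ independent of $k$, $j$ and $\sigma$. As $H$ is big, $H^0(\mathcal X,j_1H-E)$ contains some $\gamma_1\ne0$ for large $j_1$. Put $\gamma:=\gamma_0\gamma_1$.
\end{proof}

\section{Valuations on the fibers of the log canonical bundle}\label{sec:fibers}
Fix a place $w$. In this section, $X$ is a normal projective geometrically irreducible $K$-variety with function field $F$, and $\LL$ is an invertible subsheaf of the constant sheaf $\Omega^{\otimes r}$, where $r>0$.

By de Jong's theorem \cite[Theorem~7.3]{dJ96}, there are a smooth projective alteration $Y\to(X_{\Kb})_{\rm red}$ and a finite group $G$ acting on $Y$ over $X_{\Kb}$ such that $Y/G\to(X_{\Kb})_{\rm red}$ is generically purely inseparable. We fix such a $Y$. Since $X_{K^{\rm sep}}$ is normal, $Y/G\to X_{\Kb}$ has connected fibers. Hence $G$ acts transitively on the connected components of each fiber of $Y\to X_{\Kb}$.

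\subsection{Construction}
Let $y$ be a closed point of a smooth $\Kb$-variety, with chosen local parameters. For a function $f$ regular at $y$, let $w_N(f;y)$ be the minimum of $w$ on the Taylor coefficients $\partial^{[\alpha]}f(y)$ with $|\alpha|\le N$. Here $\partial^{[\alpha]}$ denotes the Hasse derivative. Each regular function has a positive $w$-adic radius of convergence. Consequently, given a morphism $(Y',y')\to(Y,y)$ of smooth pointed varieties and a unit $g$ at $y'$, there is $c$ such that
\begin{equation}\label{eq:jets}
w_N(g^kf;y')\ge w_N(f;y)+k\,w(g(y'))-cN
\end{equation}
for all $f\in\OO_{Y,y}$, $k\in\mathbb Z$ and $N\ge0$. Indeed, it suffices to choose $c$ so that the coefficients of degree $i$ of $(g/g(y'))^{\pm1}$ and of the pulled back parameters have value at least $-ci$.

\begin{defn}
Let $y\in Y(\Kb)$ lie over $z\in X$. Let $\omega$ generate $\LL$ at $z$, and let $H$ be an effective ample Cartier divisor not containing $z$. For a test set $\Sigma$, we put
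$$\nu_\Sigma(y,\omega):=\lim_{\varepsilon\to0}\ \sup\ \frac{\wt_\Sigma(\sigma)-w_N(\sigma/\omega^k;y)}{k}\in[-\infty,\infty].$$
The supremum is taken over positive integers $k,j,N$ with $j+N\le\varepsilon k$ and over $0\ne\sigma\in H^0(X,\LL^k(jH))$. For a non-zero element $e=\lambda\,\omega^a(y)$ of the fiber of $\LL^a$ at $y$, where $a>0$, we put
$$\nu_\Sigma(y,e):=w(\lambda)+a\,\nu_\Sigma(y,\omega),\qquad\nu_X(y,e):=\inf_\Sigma\nu_\Sigma(y,e).$$
\end{defn}

By \eqref{eq:jets}, the value $\nu_\Sigma(y,e)$ depends neither on the local parameters nor on $\omega$. It does not depend on $H$ either. To pass from $H$ to $H'$, multiply $\sigma$ by $g^j$, where $g\in H^0(X,lH'-H)$ is a fixed unit at $z$.

The next lemma shows that a bounded twist and jets of bounded order along one curve are enough.

\begin{lem}\label{lem:frobenius}
Let $(C,o)\to(Y,y)$ be a morphism from a smooth pointed curve whose generic point maps to a regular point $\xi$ of $X$. Then there are $j_0$ and $N_0$ with the following property. For every test set $\Sigma$ and real $\lambda<\nu_\Sigma(y,\omega)$, there are arbitrarily large $k$ and $0\ne\sigma\in H^0(X,\LL^k(j_0H))$ with
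$$\wt_\Sigma(\sigma)-w_{N_0}(\sigma/\omega^k;o)\ge\lambda k.$$
\end{lem}
\begin{proof}
Choose $x_1,\dots,x_n\in\OO_{X,z}$ whose differentials form a basis of $\Omega^1_{X/\Fp}$ at $\xi$. They form a $p$-basis of $\OO_X$ on an open neighborhood $X^\circ$ of $\xi$. We shrink $X^\circ$ so that it is disjoint from $H$ and $\omega$ generates $\LL$ on it.

Take $\lambda<\lambda'<\nu_\Sigma(y,\omega)$ and $\sigma=f\omega^k\in H^0(X,\LL^k(jH))$ such that $\wt_\Sigma(\sigma)-w_N(f;y)\ge\lambda'k$ and $(j+N)/k$ is small. Let $q$ be minimal with $q>j+N$. Then $k':=\lfloor k/q\rfloor$ is large. The functions $f_{q,\beta}$ are regular on $X^\circ$. Apply Lemma~\ref{lem:basic}(2) to the finitely many prime divisors outside $X^\circ$. It shows that the $f_{q,\beta}\,\omega^{k'}$ are sections of $\LL^{k'}(E)$ for a fixed effective divisor $E$ not containing $\xi$. Fix $j_0$ and $b\in H^0(X,j_0H-E)$ with $b(\xi)\ne0$. Then
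$$\sigma_\beta:=bf_{q,\beta}\,\omega^{k'}\in H^0(X,\LL^{k'}(j_0H)),\qquad\wt_\Sigma(\sigma_\beta)\ge\wt_\Sigma(\sigma)/q-O(1),$$
again by Lemma~\ref{lem:basic}(2).

Choose $|\alpha|\le N$ with $w(\partial^{[\alpha]}f(y))=w_N(f;y)$. Since $N<q$, the following holds in $\OO_{Y,y}$:
$$b^q\,\partial^{[\alpha]}f=\sum_\beta(bf_{q,\beta})^q\,\partial^{[\alpha]}(x^\beta).$$
Let $N_0$ be the order of $b|_C$ at $o$. We pull this identity back to $C$ and compare the coefficients of degree $qN_0$. On the left, the value is $w_N(f;y)+O(q)$. On the right, we have $w_{qN_0}(\partial^{[\alpha]}x^\beta;o)\ge-O(q)$ by convergence of the $x_i$ and \eqref{eq:jets}. Hence $w_{N_0}(bf_{q,\beta};o)\le w_N(f;y)/q+O(1)$ for some $\beta$. For large $k'$, this $\sigma_\beta$ has the required property.
\end{proof}

\begin{prop}\label{prop:parallel}
The value $\nu_X(y,e)$ depends only on $e$ and the image $z\in X(\Kb)$ of $y$, so we may write it as $\nu_X(z,e)$. If $g:V\to X_{\Kb}$ is a morphism from a projective $\Kb$-variety and $e$ trivializes $g^*\LL^a$, then $\nu_X(g(o),e(o))$ is independent of $o\in V(\Kb)$.
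\end{prop}
\begin{proof}
Let $C\to Y$ be a morphism from a smooth projective curve, let $e$ trivialize $\LL^a|_C$, and let $o,o'\in C$ map to $y,y'$. It suffices to prove that $\nu_\Sigma(y,e(o))\le\nu_\Sigma(y',e(o'))$, since equality then holds by symmetry. Indeed, $\nu_\Sigma$ is $G$-invariant, so the first assertion follows by taking curves in a fiber of $Y\to X_{\Kb}$. For the second, join two points of $V$ by a curve and lift a finite cover of it to $Y$.

Choose $\omega$ and $H$ that work at both $y$ and $y'$, and functions that are \'etale coordinates at both points. Write $e=g\omega^a$ with $g\in\Kb(C)$. Let $\lambda<\nu_\Sigma(y,\omega)$. By Lemma~\ref{lem:frobenius} for an auxiliary curve and by \eqref{eq:jets}, there are fixed $j_0,N_0$ and sections $\sigma=f\omega^k$ of $\LL^k(j_0H)$, with $k\to\infty$, such that
$$\wt_\Sigma(\sigma)-w(\partial^{[\alpha]}f(y))\ge\lambda k-O(1)\qquad\text{for some }|\alpha|\le N_0.$$
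The finitely many operators $\partial^{[\alpha]}$ preserve regularity near $y$ and $y'$, and they lower the order along any given prime divisor by a bounded amount. Thus $(\partial^{[\alpha]}f)\omega^k$ is a section of $\LL^k|_Y(E)$ for a fixed divisor $E$ avoiding $y$ and $y'$. Therefore
$$f':=g^{-\lfloor k/a\rfloor}\,(\partial^{[\alpha]}f)|_C\in H^0(C,E')$$
for a fixed effective divisor $E'$ avoiding $o$ and $o'$.

An element of $H^0(C,E')$ is determined by its jet of order $N_1:=\deg E'$ at $o'$. So $f'(o)$ is a fixed linear combination of the coefficients of this jet, and \eqref{eq:jets} gives
$$w(f'(o))\ge w_{N_0+N_1}(f;y')-\tfrac ka\,w(g(o'))-O(1).$$
It follows that $\nu_\Sigma(y',\omega)+w(g(o'))/a\ge\lambda+w(g(o))/a$, as desired.
\end{proof}

\subsection{Finiteness and adjunction}
Let $\mathbf B_-(\LL)$ be the union of the stable base loci of $\LL^k(H)$ for $k\ge1$, where $H$ is ample. It is empty when $\LL$ is nef.

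\begin{prop}\label{prop:finite}
Let $(X,\Delta)$ and $\LL$ be as in Theorem~\ref{thm:gen}. On the set of $z\in X(\Kb)$ outside $\mathbf B_-(\LL)$, the height $h_\LL$ is bounded below and $\nu_X(z,\cdot)$ is finite.
\end{prop}
\begin{proof}
Fix $z$, a point $y\in Y$ over it, and a generator $\omega$ at $z$. We first show that $\nu_\Sigma(y,\omega)<\infty$. Take $a\ge1$ such that $\LL(aH)$ is ample. On its section ring, consider $\ell(f\omega^k):=\min_\alpha(w(\partial^{[\alpha]}f(y))+c|\alpha|)$, where $c$ is so large that the generators converge. For $v\in\Sigma$, Lemma~\ref{lem:izumi} gives $\wt_v(f\omega^k)\le w_N(f;y)+cN+O(k)$, which is the required bound.

Choose a model $\mathcal X$ on which $\LL$ extends to an invertible sheaf $\mathcal M=\OO_{\mathcal X}(rK_{\mathcal X}+\Gamma)$. After twisting by a divisor from $B$, we have $\Gamma\ge r\Delta+r(d+1)A$. These choices do not depend on $z$. Let $M$ be the divisor of $\omega$ as a rational section of $\mathcal M$, and let $H$ be an effective very ample divisor on $\mathcal X$ not containing $z$.

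Given $\Sigma$, extract its valuations on a model $\mathcal X_\Sigma\to\mathcal X$, and apply Theorem~\ref{thm:gen} to $\mathcal X_\Sigma$ and the pullback of $H$. There are positive $k,j$ with $j/k\to0$ such that $\LL^k(jH)$ is generated at $z$. For these, the theorem provides
$$\sigma=f\omega^k\in H^0\bigl(\mathcal X_\Sigma,\ rk(K_{\mathcal X_\Sigma}+\Delta+(d+1)A)+(j+j_1)H\bigr)$$
such that the multiplicity $N$ of $f$ at $y$ is at most that of $\gamma$. In particular, $f\in H^0(\mathcal X,kM+(j+j_1)H)$, and
\begin{equation}\label{eq:lower}
\wt_\Sigma(\sigma)\ge-c_1k-o(k),\qquad c_1:=r(d+1)\max\{0,-w(t_1),\dots,-w(t_d)\}.
\end{equation}

Let $K'/K$ be a finite extension over which $Y$, $y$ and the local parameters are defined. Take a projective model of $Y$ mapping to $\mathcal X$, and let $I$ be the ideal of the closure of $y$. Let $B'$ be a normal projective model of $K'$ that dominates this closure and on which $w$ is a prime divisor. The leading term of $f$ is a non-zero section of $I^{(N)}/I^{(N+1)}\otimes\OO(kM+(j+j_1)H)$. The Taylor coefficients of degree $N$ are rational linear forms on the coherent sheaf $I^{(N)}/I^{(N+1)}$, so their poles are bounded. As $N$ is bounded, some coefficient $f_\alpha\in K'^\times$ of degree $N$ satisfies
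$$\dv f_\alpha+kM|_{B'}+jH|_{B'}+E\ge0$$
for a divisor $E$ on $B'$ that is independent of $k$ and $j$.

Hence $\mathcal M|_{B'}$ is pseudo-effective, and the height of $z$ computed with the model $\mathcal M$ is non-negative. Furthermore, the coefficients of an effective divisor are bounded by its degree. So $w(f_\alpha)\le c_2k+o(k)$ with $c_2$ independent of $\Sigma$. Together with \eqref{eq:lower}, this gives $\nu_\Sigma(y,\omega)\ge-c_1-c_2$ for every $\Sigma$.
\end{proof}

The next proposition plays the role of an extension theorem of Ohsawa--Takegoshi type.

\begin{prop}\label{prop:adj}
Let $(X,\Delta)$ and $\LL$ be as in Theorem~\ref{thm:gen}, and assume that $\LL$ is nef. Let $D$ be a geometrically irreducible component of $\Delta$ with coefficient one, and let $D'$ be its normalization. Regard $\LL|_{D'}$ as a sheaf of $r$-canonical forms of $K(D)$ by the residue. If $z'\in D'(\Kb)$ maps to $z\in X(\Kb)$, then $\nu_{D'}(z',\cdot)=\nu_X(z,\cdot)$.
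\end{prop}
\begin{proof}\setcounter{step}{0}
Choose $\omega$ and $H$ at $z$, and put $\bar\omega:=\Res\omega$. Set
$$V_{m,i,j}:=H^0\bigl(X,\,m(K_X+D)+ir(\Delta-D)+jH\bigr),\qquad\RR:=\bigoplus\Res(V_{m,i,j})\,U^iT^j.$$
Note that $V_{rk,k,j}=H^0(X,\LL^k(jH))$. The ring $\RR\subseteq\mathcal K(K(D))$ satisfies the standing assumptions of Section~\ref{sec:filtration}. Indeed, it is stable under $\kappa$ by \eqref{eq:cartier}, and poles other than $D$ can be cleared by sections of multiples of $H$ that do not vanish on $D$. Fix a $p$-basis $x$ of $K(D)$ and $b=\gamma T^{j_1}$ as in Proposition~\ref{prop:max}.

Let $Y'$ be the alteration chosen for $D'$. In a component of $Y\times_{X_{\Kb}}Y'$ that dominates $Y'$, take a point over $z'$ and join it to a general point. We obtain a smooth pointed curve $(C,o)$ mapping to $(Y,y)$ and $(Y',y')$, where $y$ lies over $z$ and $y'$ over $z'$. We may assume that its generic point maps to a point $\xi\in D$ at which $X$ and $D$ are regular and $\gamma$ does not vanish.

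\begin{step}
We prove that $\nu_X(z,\omega)\le\nu_{D'}(z',\bar\omega)$. Let $\Sigma'$ be a test set for $K(D)$. By Lemma~\ref{lem:residue}, there is a test set $\Sigma$ for $F$ with $\wt_\Sigma(\sigma)\le\wt_{\Sigma'}(\Res\sigma)$ for all $\sigma\in V_{rk,k,j}$ with $k\ge1$. Let $\lambda<\nu_\Sigma(y,\omega)$, and take the sections $\sigma$ given by Lemma~\ref{lem:frobenius} for $C$. Since $C\to X$ factors through $Y'$, their residues are non-zero, and \eqref{eq:jets} gives
$$\wt_{\Sigma'}(\Res\sigma)-w_{N_0}(\Res\sigma/\bar\omega^k;y')\ge\lambda k-O(1).$$
Thus $\nu_\Sigma(y,\omega)\le\nu_{\Sigma'}(y',\bar\omega)$.
\end{step}

\begin{step}
For the converse, fix a test set $\Sigma$ for $F$, and define
$$\mu(\tau U^iT^j):=\sup\{\wt_\Sigma(\sigma)\mid\sigma\in V_{m,i,j},\ \Res\sigma=\tau\}.$$
We check that $\mu$ is a Cartier filtration. Conditions (F1) and (F3) are inherited from $\wt_\Sigma$. Every element of $\RR^\bullet$ divides one of the form $gT^j$ with $g\in K(D)$ and $j>0$, so it is enough to prove finiteness and (F2) for these. Fix $v\in\Sigma$ and a divisorial $u_0\in\Val_w(K(D))$. Apply Lemma~\ref{lem:izumi} to the section ring of $H$ and the semivaluation $f\mapsto u_0(f|_D)$. We get $\mu(g^NT^{jN})\le Nu_0(g)+O(N)$, as required.

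Multiplying $\gamma$ by a power of $\pi$, we may assume that $\mu(b)\ge0$. Every admissible $\ell$ is then non-negative on $U$, $T$ and $b$. Moreover $v_\ell\in\Val_w(K(D))$, because $\mu\ge w$ on $K^\times$.
\end{step}

\begin{step}
Fix $a\ge1$. We show that there is a test set $\Sigma'$ for $K(D)$ such that
\begin{equation}\label{eq:extension}
\mu(\tau U^{al}T^lb^l\eta_x)\ge\wt_{\Sigma'}(\tau)-l\qquad\text{for all }l\ge1,\ 0\ne\tau\in\Res V_{ral,al,l}.
\end{equation}
By Proposition~\ref{prop:max}, it is enough to obtain this lower bound for $\ell(\tau U^{al}T^lb^l)$, for every admissible $\ell$. Since $\LL^a(H)$ is ample, $\bigoplus_{l\ge0}\Res V_{ral,al,l}$ is a finitely generated $K$-algebra. We have $\ell\ge\mu$ on its generators. Hence Lemma~\ref{lem:izumi} gives $c_a$, independent of $\ell$, with
$$\ell(\tau U^{al}T^l)\ge\wt_{u_0}(\tau)-c_al.$$
This settles the case $\ell(b)\ge c_a$, provided that we put $u_0$ into $\Sigma'$.

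Suppose that $\ell(b)<c_a$. We have $\ell\ge\mu$ on $bx_i^{\pm1}$ and $b\eta_x^{-1}$. So $|v_\ell(x_i)|$ and $\wt_{v_\ell}(\eta_x)\le\ell(\eta_x)$ are bounded independently of $\ell$. Apply Corollary~\ref{cor:finite}, with $\delta=1/a$, to an affine open subset of $D'\setminus H$ on which $\bar\omega$ generates $\LL|_{D'}$. We obtain $\Sigma'$ such that $\ell(\tau)\ge\wt_{v_\ell}(\tau)\ge\wt_{\Sigma'}(\tau)-l$ for all such $\ell$. This proves \eqref{eq:extension}.
\end{step}

\begin{step}
Let $\lambda<\nu_{D'}(z',\bar\omega)$. We show that $\nu_\Sigma(y,\omega)\ge\lambda$. In this step, terms $O(1)$ may depend on $a$, but the constants $c_1,c_2$ do not. Take $\Sigma'$ as in Step~3. By Lemma~\ref{lem:frobenius} for $D'$, there are sections $f\bar\omega^k\in H^0(D',\LL^k(j_0H))$, with $k\to\infty$, such that
$$\wt_{\Sigma'}(f\bar\omega^k)-w_{N_0}(f;o)\ge\lambda k.$$
Put $l:=\lceil k/a\rceil$. Choose a section $g$ of a multiple of $H|_D$ with $g(\xi)\ne0$ that vanishes to high order along the non-normal locus of $D$ and along the poles of $\bar\omega$. We can arrange, with $g$ and $j_2$ independent of $k$, that $\tau:=gf\bar\omega^{al}\in H^0(D,\LL^{al}(j_2H))$. By Serre vanishing for $\LL^a(H)$, we have $\tau\in\Res V_{ral,al,l}$ for large $l$.

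Use \eqref{eq:extension} to lift $\tau\gamma^l\eta_x$, and multiply the result by a fixed lift of $\gamma\eta_x^{-1}$ in $V_{-1,0,j_1}$. With $j:=l+(l+1)j_1$, we get $\sigma\in H^0(X,\LL^{al}(jH))$ such that
$$\Res\sigma=g\gamma^{l+1}f\,\bar\omega^{al},\qquad\wt_\Sigma(\sigma)\ge\wt_{\Sigma'}(f\bar\omega^k)-l-O(1).$$
On $C$, each of $g$ and $\gamma$ is a unit times a power of the local parameter. Put $N:=N_0+\ord_o(g\gamma^{l+1})$. By \eqref{eq:jets},
$$w_N(\sigma/\omega^{al};y)\le w_{N_0}(f;o)+c_1l+O(1).$$
Therefore $j+N\le c_2l+O(1)$ and
$$\wt_\Sigma(\sigma)-w_N(\sigma/\omega^{al};y)\ge\lambda al-c_2l-O(1).$$
Divide by $al$, and let first $l$ and then $a$ tend to infinity. We obtain $\nu_\Sigma(y,\omega)\ge\lambda$.\qedhere
\end{step}
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]\setcounter{step}{0}
Fix an even $r>0$ such that $r\Delta$ is integral and $\LL:=\OO_X(r(K_X+\Delta))$ is invertible.

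\begin{step}
We reduce to a finitely generated field. Note that being nef, numerically trivial or torsion is unaffected by field extensions. Choose a finitely generated subfield $K_0\subseteq\Bbbk$ over which $X$, $\Delta$, $\LL$, the normalization and the conductor are defined. The resulting pair $(X_0,\Delta_0)$ is slc. Indeed, the conditions other than log canonicity descend by faithful flatness. If a crepant boundary on a normal birational model of $X_0$ had a coefficient greater than one, this would persist after base change and normalization, since normalization only adds an effective conductor.

The slc property is also preserved by a finitely generated separable extension $K/K_0$. To check log canonicity, let $t$ be a separating transcendence basis of $K/K_0$, and use $p$-bases of the form $(x,t)$. They show that the weight of a local generator of $\LL$ at a valuation is at least its weight at the restricted valuation, which is non-negative by Corollary~\ref{cor:lc}.

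We may therefore assume that $X$ is defined over an infinite finitely generated field $K$, and that $Z\subseteq X_{\Kb}$ is connected. We may also assume that the components $X_i$ of the normalization $\overline X$, and those of the conductor on $\overline X$, are geometrically irreducible.
\end{step}

\begin{step}
Fix a place $w$ and a point $z\in X(\Kb)$. By Propositions~\ref{prop:parallel} and~\ref{prop:finite}, each $z_1\in X_i(\Kb)$ over $z$ defines a real-valued function $\nu_{X_i}(z_1,\cdot)$ on the non-zero elements of the fiber of $\LL^a$ at $z$. We show that it does not depend on $z_1$.

The points over $z$ correspond to the irreducible components of the strict henselization of $X$ at $z$. This scheme is $S_2$, so it is connected in codimension one \cite{Har62}. It is thus enough to compare two distinct points $z_1,z_2$ whose branches meet in codimension one. In this case, $(z_1,z_2)$ lies on a subvariety $W\subset\overline X\times_X\overline X$ that is not contained in the diagonal and whose generic point lies over a node. This node has two geometric branches, and $W$ is generically the graph of the involution exchanging them. Hence both projections identify the normalization $W'$ of $W$ with the normalization of a component of the conductor.

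The residues of a local generator of the canonical sheaf of $X$ along the two branches differ by a sign. Since $r$ is even, the two projections induce the same embedding of $\LL|_{W'}$ into the $r$-canonical forms of $K(W)$. By Proposition~\ref{prop:adj}, the functions defined by $z_1$ and $z_2$ both equal $\nu_{W'}(z',\cdot)$, where $z'$ is a point over $(z_1,z_2)$.

We denote the common function by $\nu_w(z,\cdot)$. It satisfies $\nu_w(z,\lambda e)=w(\lambda)+\nu_w(z,e)$ for $\lambda\in\Kb^\times$.
\end{step}

\begin{step}
We prove the assertion. Let $V=\coprod V_l$ be the normalization of the reduced preimage of $Z$ in $\overline X_{\Kb}$, and let $g:V\to Z$ be the induced finite surjective morphism. By Proposition~\ref{prop:finite} and Lemma~\ref{lem:height}, $g^*\LL^a$ has a trivialization $e$ for some $a>0$. Since $Z$ is connected, we can order the $V_l$ so that each image meets an earlier one. We rescale $e$ on each $V_l$ in turn, so that it agrees at one point of $Z$ with its value on an earlier component.

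By Step~2 and Proposition~\ref{prop:parallel}, for every place $w$ the function $o\mapsto\nu_w(g(o),e(o))$ is now a finite constant on all of $V(\Kb)$. Thus, whenever $g(o)=g(o')$, the ratio $e(o)/e(o')\in\Kb^\times$ has value zero at all places, so it is a root of unity.

This ratio is a regular function on the proper reduced scheme $(V\times_ZV)_{\rm red}$, so it takes finitely many values. After replacing $e$ by a power, its two pullbacks to $(V\times_ZV)_{\rm red}$ agree. Sections of a line bundle on a perfect scheme satisfy descent along perfections of proper surjective morphisms \cite[Theorem~4.1]{BS17}. Hence $e^q$ descends to a section of $\LL^{aq}|_Z$ for some $q$. This section vanishes nowhere, so $\LL|_Z$ is torsion.\qedhere
\end{step}
\end{proof}

\begin{rem}
When $X$ is normal, Proposition~\ref{prop:adj} is not needed. In that case, the same proof works if we replace the nefness of $K_X+\Delta$ by the assumption that $Z$ is disjoint from $\mathbf B_-(\LL)$.
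\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:semiample}]
We prove (1). Semi-ampleness can be checked after base change to an uncountable algebraically closed field $\Bbbk'$. There are a morphism $\varphi:Z_{\Bbbk'}\to S$ with $\varphi_*\OO=\OO_S$ and an ample $\mathbb Q$-line bundle $\mathcal A$ on $S$ such that $g^*\LL\equiv\varphi^*\mathcal A$. Applying Theorem~\ref{thm:main} to the scheme-theoretic images of the closed fibers of $\varphi$, we see that $g^*\LL$ is torsion on these fibers. Over an uncountable field of positive characteristic, a line bundle that is semi-ample on all closed fibers of a projective morphism is relatively semi-ample \cite[Theorem~1.2]{CT20}. Hence $g^*\LL\sim_{\mathbb Q}\varphi^*\mathcal A'$ for some $\mathcal A'$, and $\mathcal A'\equiv\mathcal A$ is ample.

In positive characteristic, a nef line bundle on a projective scheme is semi-ample if its restriction to the exceptional locus is so \cite[Theorem~0.2]{Kee99}. Thus (2) follows from Theorem~\ref{thm:main}.
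\end{proof}

\end{document}
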